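\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[UKenglish]{babel}
\usepackage{amsmath,amssymb,amsthm,bm,mathtools,enumitem,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb S^1}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\A}{\mathcal A}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\uu}{\bm u}
\newcommand{\nn}{\bm n}
\newcommand{\ee}{\bm e}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sech}{sech}
\allowdisplaybreaks

\title{Steady irrotational capillary drops of arbitrary genus}
\author{Claude}
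\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study bounded drops of ideal liquid in steady irrotational motion, held together by surface tension alone. By Alexandrov's theorem, a drop at rest is a ball. We prove that motion removes every restriction on the genus: for each $g\ge1$ there are infinitely many steady irrotational drops whose free surface is a smooth embedded surface of genus $g$. For $g\ge2$ the drops look like wheels. The rim is a closed jet, and the spokes are strings of almost static spheres joined by catenoidal necks, close to the singular limit of unduloids. The key is that a thin circulating ring resists deformation like an elastic hoop, and can therefore carry the tension of the spokes.
\end{abstract}
\maketitle

\section{Introduction}
We study steady capillary drops, that is, bounded bodies of ideal liquid which are held together by surface tension and whose shape and velocity field do not change in time. If the liquid is at rest, its surface has constant mean curvature. Alexandrov's theorem \cite{Alexandrov} says that a closed connected embedded surface with this property is a round sphere. Unbounded jets have more static shapes, namely Delaunay's unduloids. Otsetova, Wahlén and Weber \cite{OWW} proved that an irrotational flow can be switched on in each of them, in agreement with the computations in \cite{VMS}; waves bifurcating from flat jets were constructed in \cite{EWW}. For drops, a continuation of this kind can only start from the ball and does not change its topology. This leaves the question whether motion creates shapes that statics forbids. Which closed surfaces bound a steady drop? We show that every genus occurs, and that no vorticity is needed.

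Let $\Omega\subset\R^3$ be a bounded domain with connected boundary $\Sigma$ and outer unit normal $\nn$. With unit density and no gravity, the steady Euler equations read $(\uu\cdot\nabla)\uu+\nabla p=0$, $\dv\uu=0$ in $\Omega$, with $\uu\cdot\nn=0$ and $p=\sigma H$ on $\Sigma$. Here, $\sigma>0$ is the coefficient of surface tension and $H$ is the sum of the principal curvatures, so that $H=2$ for the unit ball. Rescaling $\uu$, we take $\sigma=1$. For irrotational flow, the momentum equation says that $p=Q-\frac12|\uu|^2$ with a constant $Q$, and we arrive at the problem
\begin{subequations}\label{eq:problem}
\begin{align}
\dv\uu=0,\quad\curl\uu&=0&&\text{in }\Omega,\label{eq:harmonic}\\
\uu\cdot\nn&=0&&\text{on }\Sigma,\label{eq:tangent}\\
H+\tfrac12|\uu|^2&=Q&&\text{on }\Sigma.\label{eq:Bernoulli}
\end{align}
\end{subequations}
It is invariant under the dilations $(\Omega,\uu,Q)\mapsto(L\Omega,L^{-1/2}\uu(\cdot/L),Q/L)$. A solution of \eqref{eq:harmonic}, \eqref{eq:tangent} is determined by its circulations along closed curves in $\Omega$.

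Recent work on drops has concentrated on genus zero. See \cite{BJL} for irrotational waves rotating on a nearly spherical drop, \cite{MNS} for steady drops and bubbles in a second fluid, and \cite{BLL} for rigidity in the case of constant vorticity. Rigidly rotating tori of revolution are classical \cite{Gulliver}. The closest result to ours is due to Kapouleas \cite{KapDrops}, who built slowly rotating drops from spheres joined by small necks and balanced the necks by the centrifugal force. Such drops have non-zero vorticity and, unless they are axisymmetric, are stationary only in a rotating frame. Compact surfaces of constant mean curvature with higher genus exist \cite{KapCompact}, but they necessarily intersect themselves. Embedded equilibria made of unduloids or touching spheres are also known in the nuclear liquid drop model \cite{dPMZ,dPFM}, where Coulomb repulsion provides the balance. Problem \eqref{eq:problem} has no body force. To our knowledge, no steady drop of genus $g\ge2$ was known.

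Our construction rests on the following picture. A catenoidal neck of radius $\tau$ pulls the two bodies it joins together with force $2\pi\tau$. In a static cluster of spheres, nothing can hold back the outermost one. On the other hand, in a jet of radius one and speed one the pressure and the momentum flux, each contributing $\pi$, cancel the tension $2\pi$ of the surface. Such a jet can be closed up to a ring, and we use this ring as a rigid frame to which strings of spheres are attached. These strings are the singular limit of unduloids which was left out in \cite{OWW}.

The paper is organised as follows. In Section \ref{sec:Rings} we construct thin rings. This is a problem for an ordinary differential equation, and we claim no novelty for it. The key property is their non-degeneracy under three-dimensional perturbations, Lemma \ref{lma:key}. It comes from the expansion \eqref{eq:hoop} of a small eigenvalue, and requires that no stationary capillary wave fits around the ring. We then assemble rings and balls into configurations which we call wheels. In Section \ref{sec:Reformulation} we replace the contact points of a wheel by necks and rewrite \eqref{eq:problem} as a fixed-point equation. In Section \ref{sec:Main} we state and prove the main result, Theorem \ref{thm:Main}. In short, it says that
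\begin{itemize}
\item the only solution of genus zero is the ball at rest, while
\item there are infinitely many solutions of each genus $g\ge1$, and
\item every wheel is a limit of smooth solutions.
\end{itemize}

Several tools come from the theory of constant mean curvature surfaces. Inserting catenoids at points of tangency follows Mazzeo, Pacard and Pollack \cite{MPP}. Solving modulo a cokernel, adjusting the necks to remove it, and using Schauder's theorem in a weak topology are ideas of Kapouleas \cite{KapComplete}. Our force identity is a version of the balancing formula in \cite{KKS}, and resonances of thin tubes are avoided as in \cite{MP}. The additional difficulty here is that the velocity is of order one at the necks on the rim and depends non-locally on the degenerating domain. We control it by an energy estimate which is accurate enough because we cut off the catenoids at the small radius $\tau^{1/4}$.

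\section{Rings and wheels}\label{sec:Rings}
Throughout, $\alpha\coloneqq\frac12$ and $(r,\vartheta,x_3)$ are cylindrical coordinates. For $m\ge2$, let $G_m$ be the group generated by the rotation through $2\pi/m$ about the $x_3$-axis and the reflections in the planes $x_2=0$ and $x_3=0$.

For small $\kappa>0$ we put
\[y\coloneqq(\kappa^{-1}-r,x_3),\qquad s\coloneqq\vartheta/\kappa,\qquad h\coloneqq\kappa r=1-\kappa y_1,\]
so that the Euclidean metric is $|dy|^2+h^2ds^2$. Consider the solid of revolution with cross-section $\omega=\{|y|<1+\rho(\theta)\}$, where $\theta$ is the polar angle of $y$ and $\rho\in C^{2,\alpha}(\T)$ is small and even. The field $\uu=\Gamma\nabla s$ satisfies \eqref{eq:harmonic} and \eqref{eq:tangent}. We choose $\Gamma$ such that its flux through $\omega$ is $\pi$. Denoting the curvature and the outer normal of $\partial\omega$ by $k_\omega$ and $\nu=(\nu_1,\nu_2)$, we can write \eqref{eq:Bernoulli} as
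\begin{equation}\label{eq:ring}
k_\omega-\frac{\kappa\nu_1}{h}+\frac{\Gamma^2}{2h^2}-Q=0\quad\text{on }\partial\omega,\qquad\Gamma=\pi\Big(\int_\omega h^{-1}\,dy\Big)^{-1}.
\end{equation}
This equation also makes sense for $\kappa\le0$, and it is invariant under $(\kappa,y_1)\mapsto(-\kappa,-y_1)$.

\begin{lemma}\label{lma:ring}
For small $|\kappa|$, there is an analytic family $(\rho_\kappa,Q(\kappa))$ of solutions to \eqref{eq:ring} with $\rho_{-\kappa}(\theta)=\rho_\kappa(\pi-\theta)$, $Q(-\kappa)=Q(\kappa)$, and
\[\rho_\kappa=O(\kappa^2),\qquad Q(\kappa)=\tfrac32-\tfrac18\kappa^2+O(\kappa^4).\]
\end{lemma}
\begin{proof}
Let $q=Q-\frac32$. The left-hand side of \eqref{eq:ring} is analytic in $(\kappa,\rho,q)$ and vanishes at the origin. There, its $\kappa$-derivative is $-\cos\theta+\cos\theta=0$, and its $\rho$-derivative is $\rho\mapsto-\rho''-\rho-2\langle\rho\rangle$, where $\langle\rho\rangle$ is the mean. Among even functions, the kernel and cokernel of this operator are spanned by $\cos\theta$. Hence there is a unique small $\rho=\rho(\kappa,q)$ orthogonal to $\cos\theta$ for which the left-hand side equals $c\cos\theta$ with a constant $c$, and $\rho=O(\kappa^2+|q|)$.

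We multiply by $h\nu_1$ and integrate over $\partial\omega$. Frenet's equations give $\int(k_\omega h-\kappa\nu_1)\nu_1\,dl=-\kappa|\partial\omega|$. Applying the divergence theorem to the other terms, we find
\[c\int_{\partial\omega}h\nu_1\cos\theta\,dl=\kappa B,\qquad B\coloneqq Q|\omega|-|\partial\omega|+\frac{\Gamma^2}2\int_\omega h^{-2}\,dy.\]
Up to errors $O(|\kappa|^3+|\kappa q|+q^2)$, we have $|\omega|=\pi(1+2\langle\rho\rangle)$, $|\partial\omega|=2\pi(1+\langle\rho\rangle)$,
\[\int_\omega h^{-1}=|\omega|+\frac\pi4\kappa^2,\qquad\int_\omega h^{-2}=|\omega|+\frac{3\pi}4\kappa^2,\]
and therefore $B=\pi(q+\kappa^2/8)$. We solve $B=0$ for $q$ by the implicit function theorem, and then $c=0$. The symmetries follow from uniqueness.
\end{proof}

For $\kappa>0$, we call this solution, and each of its dilations, the \emph{ring} $R_\kappa$. Its cross-section is strictly convex. After dilating it to $Q=2$, its inner and outer equators have radii
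\begin{equation}\label{eq:radii}
r_\pm(\kappa)=\tfrac34(\kappa^{-1}\pm1)+O(\kappa),\qquad r_\pm'(\kappa)=-\tfrac34\kappa^{-2}+O(1).
\end{equation}

Let us linearise \eqref{eq:problem} at the ring of Lemma \ref{lma:ring}, keeping $Q$ fixed. Let $\xi$ be the normal displacement of $\Sigma$ and $\gamma$ the relative change of the circulation. The velocity changes by $\gamma\uu+\nabla\dot\psi$, where $\Delta\dot\psi=0$ in $\Omega$ and $\partial_{\nn}\dot\psi=\dv_\Sigma(\xi\uu)=\uu\cdot\nabla\xi$ on $\Sigma$. With $A$ the second fundamental form, \eqref{eq:Bernoulli} becomes
\begin{equation}\label{eq:linearised}
-\Delta_\Sigma\xi-|A|^2\xi+\tfrac12\xi\,\partial_{\nn}|\uu|^2+\uu\cdot\nabla\dot\psi+\gamma|\uu|^2=0.
\end{equation}
For $\gamma=0$ and $\xi=f(\theta)e^{iks}$, with $k\ne0$ and $f$ even, we have $\dot\psi=i\Gamma kv(y)e^{iks}$, where
\begin{equation}\label{eq:v}
\dv(h\nabla v)=k^2v/h\quad\text{in }\omega,\qquad\partial_\nu v=f/h^2\quad\text{on }\partial\omega.
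\end{equation}
Thus \eqref{eq:linearised} reduces to $L_{\kappa,k}f=0$, where
\[L_{\kappa,k}f\coloneqq-\frac{(hf')'}h+\Big(\frac{k^2}{h^2}-|A|^2+\frac{\Gamma^2\kappa\nu_1}{h^3}\Big)f-\frac{\Gamma^2k^2v}{h^2}\]
and primes denote derivatives with respect to arc length on $\partial\omega$. We consider this operator for all real $k\neq0$ and all small $|\kappa|$. At $\kappa=0$ it has the eigenfunctions $\cos l\theta$, $l\ge0$, and the eigenvalues are given by Rayleigh's formula \cite{Rayleigh},
\[D_l(k)=l^2-1+k^2-\frac{k^2}{g_l(k)},\qquad g_l(k)\coloneqq\frac{kI_l'(k)}{I_l(k)},\]
with the modified Bessel functions $I_l$.

The number $g_l(k)$ is the mean of the exponents $l,l+2,\dots$ in the power series of $I_l$, weighted by the terms of the series, and $kg_l'(k)$ is their variance. So $g_l>l$ and $g_l'>0$ for $k>0$, and $g_1=1+k^2/4+O(k^4)$. It follows that $D_l\ge l^2-1$ for $l\ge2$, that $D_1(k)>0$ for $k>0$, and that
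\begin{equation}\label{eq:D1}
D_1(k)=\tfrac14k^4+O(k^6).
\end{equation}
Moreover, $D_0(k)/k^2$ has positive derivative for $k>0$. The recurrences $kI_0=2I_1+kI_2$ and $kI_1=4I_2+kI_3$ show that $k^2/g_0=kI_0/I_1$ lies strictly between $2$ and $2+k^2/4$. Hence $D_0(0)=-3$, and $D_0$ has exactly one positive zero $k_0$, which is simple and satisfies
\begin{equation}\label{eq:k0}
\sqrt3<k_0<2.
\end{equation}

We call a ring \emph{$m$-non-degenerate} if $(\xi,\gamma)=0$ is the only solution of \eqref{eq:linearised} for which $\xi$ is $G_m$-invariant and vanishes at some point of the inner or the outer equator. This property is invariant under dilations. The following lemma is the basis of everything else.

\begin{lemma}\label{lma:key}
Let $m\ge2$. If $\kappa>0$ is sufficiently small and
\begin{equation}\label{eq:nonresonance}
\dist\Big(\frac{k_0}{m\kappa},\Z\Big)\ge\frac17,
\end{equation}
then $R_\kappa$ is $m$-non-degenerate.
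\end{lemma}
\begin{proof}
We first extend $L_{\kappa,k}$ to $k=0$. Write the solution of \eqref{eq:v} as $v=k^{-2}\bar f+\tilde v$, where $\bar f$ is a constant and $\int_\omega\tilde v/h=0$. Then
\[\dv(h\nabla\tilde v)-k^2\tilde v/h=\bar f/h,\qquad\partial_\nu\tilde v=f/h^2,\qquad\bar f=\int_{\partial\omega}\frac fh\,dl\Big/\int_\omega\frac{dy}h.\]
This problem is uniquely solvable for all real $k$, including $k=0$, and $k^2v=\bar f+k^2\tilde v$. So $L_{\kappa,k}$ is a family of operators from $H^2(\T)$ to $L^2(\T)$, acting on even functions, which is analytic in $(\kappa,k)$. By Green's formula it is self-adjoint with respect to the measure $h\,dl$, and its resolvent is compact. At $k=0$ its last term is $-\bar f|\uu|^2$, and $\gamma=-\bar f$ is precisely the change of circulation which keeps the flux fixed. Thus $L_{\kappa,0}$ is the linearisation of $H+\frac12|\uu|^2$ among solids of revolution with flux $\pi$. Finally, $L_{\kappa,k}$ is even in $k$, and $L_{-\kappa,k}$ is conjugate to $L_{\kappa,k}$ under $\theta\mapsto\pi-\theta$. Therefore every simple eigenvalue at $\kappa=0$ continues to an analytic function which is even in $\kappa$.

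The eigenvalues of $L_{0,0}$ are $-3,0,3,8,\dots$, all simple. Near $(\kappa,k)=(0,0)$ there is hence a single small eigenvalue $\lambda(\kappa,k)$, and it is analytic in $(\kappa^2,k^2)$. We claim that
\begin{equation}\label{eq:hoop}
\lambda(\kappa,k)=\tfrac14(k^2-\kappa^2)^2+O\big((\kappa^2+k^2)^3\big).
\end{equation}
It is enough to know $\lambda$ on three lines.
\begin{enumerate}[label=(\roman*)]
\item By \eqref{eq:D1}, $\lambda(0,k)=k^4/4+O(k^6)$.
\item A horizontal translation of the ring gives the solution $\xi=\nu_1\cos\kappa s$, $\gamma=0$ of \eqref{eq:linearised}. So $\lambda(\kappa,\kappa)=0$.
\item The normal velocity of the family of rings with respect to $\kappa$ is $\kappa^{-2}f$, where $f=\nu_1+O(\kappa^3)$, because $r=\kappa^{-1}-y_1$ and $\partial_\kappa\rho_\kappa=O(\kappa)$. Consequently,
\[L_{\kappa,0}f=\kappa^2Q'(\kappa)=-\tfrac14\kappa^3+O(\kappa^5).\]
Let $f_1$ be the orthogonal projection of $f$ onto the eigenspace of $\lambda(\kappa,0)$. The other eigenvalues stay away from zero, so $f_1=\nu_1+O(\kappa^3)$ in $L^2$. Since $\int\nu_1h\,dl=-\kappa|\omega|$, testing with $f_1$ gives
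\[\lambda(\kappa,0)(\pi+O(\kappa))=\kappa^2Q'(\kappa)\big(-\pi\kappa+O(\kappa^3)\big).\]
So $\lambda(\kappa,0)=\kappa^4/4+O(\kappa^5)$.
\end{enumerate}
By (i) and (iii), $\lambda$ has no quadratic terms and the coefficients of $k^4$ and $\kappa^4$ are $\frac14$. By (ii), the coefficient of $\kappa^2k^2$ is then $-\frac12$. This proves \eqref{eq:hoop}.

Now let $(\xi,\gamma)$ be a solution of \eqref{eq:linearised} with $G_m$-invariant $\xi$. The non-constant Fourier modes of $\xi$ in $s$ have wavenumbers $k=jm\kappa$, $j\ge1$, and lie in the kernel of $L_{\kappa,k}$. We show that these kernels are trivial.

By \eqref{eq:hoop}, there is $k_1>0$ such that $\lambda(\kappa,k)>0$ for $2\kappa\le k\le k_1$. For $k\ge1$, testing \eqref{eq:v} with $v$ and using the trace inequality $k\|v\|_{L^2(\partial\omega)}^2\le C\int_\omega(|\nabla v|^2+k^2v^2)$ gives $\|v\|_{L^2(\partial\omega)}\le Ck^{-1}\|f\|_{L^2}$. So $L_{\kappa,k}$ is positive for $k\ge k_2$, with $k_2$ independent of $\kappa$. For $k\in[k_1,k_2]$, the operator $L_{0,k}$ is invertible except at $k_0$, where zero is a simple eigenvalue. Near $(0,k_0)$, the only small eigenvalue of $L_{\kappa,k}$ is $D_0(k)+O(\kappa^2)$, by evenness in $\kappa$. It does not vanish at $k=jm\kappa$, since $D_0'(k_0)\ne0$ and $|k-k_0|\ge m\kappa/7$ by \eqref{eq:nonresonance}.

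Hence $\xi$ is axisymmetric. Consider the axisymmetric linearised problem in which $Q$ may vary as well. As $\lambda(\kappa,0)\ne0$, the operator $L_{\kappa,0}$ is invertible, so a solution is determined by the variations of $Q$ and of the flux. The solution space is therefore spanned by the derivative along the family of Lemma \ref{lma:ring} and by the infinitesimal dilation. These are independent, because the first keeps the flux fixed and the second does not. The product of $Q/2$ and the radius of an equator is invariant under dilations and equals $r_\pm(\kappa)$ along the family. Suppose that $Q$ is fixed and $\xi$ vanishes on that equator. Then the variation of the product is zero, so by \eqref{eq:radii} our solution is a multiple of the dilation. Since dilations change $Q$, this multiple is zero.
\end{proof}

From now on we fix $Q=2$, so that unit balls at rest solve \eqref{eq:problem}. A \emph{wheel} consists of an integer $m\ge2$ and closed bodies $K_0,\dots,K_{N+1}$, $N\ge1$, together with their images under $G_m$, with the following properties.
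\begin{itemize}
\item The \emph{rim} $K_{N+1}$ is an $m$-non-degenerate ring. The \emph{hub} $K_0$ is either such a ring too, or $m=2$ and it is the unit ball centred at the origin.
\item $K_1,\dots,K_N$ are unit balls centred on the positive $x_1$-axis, in this order, between hub and rim.
\item For $1\le j\le N+1$, the bodies $K_{j-1}$ and $K_j$ touch at one point $P_j$ of the positive $x_1$-axis, and the gap between them has positive definite Hessian at $P_j$. Apart from these contacts and their images, the bodies are disjoint.
\end{itemize}

\begin{proposition}\label{prop:wheels}
There are wheels
\begin{enumerate}[label=(\alph*)]
\item with $m=2$ whose hub is a ball;
\item with $N=1$ whose hub is a ring, for every $m\ge2$.
\end{enumerate}
\end{proposition}
\begin{proof}
A thin ring lies in $\{r_-\le r\le r_+\}$ and meets the boundary of this set only along its equators. Its principal curvatures there are larger than $-1$. So a unit ball placed against an equator touches the ring in the required way, and it remains to match the radii while respecting \eqref{eq:nonresonance}.

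(a) For large $N$, define $\kappa_N$ by $r_-(\kappa_N)=2N+1$, and centre $K_j$ at $(2j,0,0)$, $0\le j\le N$. By \eqref{eq:radii}, $\kappa_N^{-1}=(8N+7)/3+o(1)$. The difference of two consecutive numbers $k_0/(2\kappa_N)$ thus tends to $4k_0/3$. By \eqref{eq:k0}, this limit has distance more than $0.3>\frac27$ from $\Z$. So \eqref{eq:nonresonance} holds for at least one of any two consecutive large $N$.

(b) Given a small parameter $\kappa$ for the hub, define the parameter $\tilde\kappa$ of the rim by $r_-(\tilde\kappa)=r_+(\kappa)+2$. Then $k_0/(m\tilde\kappa)-k_0/(m\kappa)\to b\coloneqq14k_0/(3m)$ as $\kappa\to0$. Two arcs of length $\frac27$ cannot cover $\R/\Z$, so there is $x$ such that both $x$ and $x+b$ have distance more than $\frac17$ from $\Z$. We take $\kappa$ small with $k_0/(m\kappa)\in x+\Z$. Then both rings satisfy \eqref{eq:nonresonance}, and the $m$ balls between them are disjoint.
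\end{proof}

\section{Reformulation of the equations}\label{sec:Reformulation}
We fix a wheel and write $G=G_m$. Constants may depend on the wheel, but on nothing else. All constructions are described on the positive $x_1$-axis and carried to the other spokes by $G$.

\subsection{Deforming the bodies}
Let $S$ be the disjoint union of the boundaries of all bodies. It contains two copies of $P_j$, namely $P_j^-\in\partial K_{j-1}$ and $P_j^+\in\partial K_j$. Choose a smooth $G$-equivariant vector field $V$ on $S$ with $V\cdot\nn>0$ and $V=\mp\ee_1$ near $P_j^\pm$. Let $X$ be the Banach space of pairs $(w,\gamma)$, where $\gamma$ has one real component for each ring and $w\in C^{2,\alpha}(S)$ is $G$-invariant and satisfies
\begin{equation}\label{eq:contact}
w(P_j^+)+w(P_j^-)=0\quad(1\le j\le N+1),\qquad w(P_1^-)=0\ \text{ if the hub is a ring}.
\end{equation}
For small $(w,\gamma)\in X$, we displace $S$ by $wV$. By \eqref{eq:contact} and symmetry, the deformed bodies still touch tangentially on the axis, and they do not meet elsewhere.

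On a deformed ball we put $\uu_0=0$. On a deformed ring, $\uu_0$ is the solution of \eqref{eq:harmonic}, \eqref{eq:tangent} whose circulation is the original one multiplied by $1+\gamma$, with the corresponding component of $\gamma$. It is a multiple of $\nabla\vartheta$ plus the gradient of a solution to a Neumann problem. By Schauder estimates, $\uu_0$ is uniformly bounded in $C^{1,\alpha}$. Pulling the Neumann problem back to the fixed bodies shows that
\[\E_0(w,\gamma)\coloneqq H+\tfrac12|\uu_0|^2-2\]
defines a smooth map from a neighbourhood of $0\in X$ to the space $C_G^\alpha(S)$ of $G$-invariant functions. Clearly, $\E_0(0)=0$.

For $1\le j\le N$, choose a smooth $G$-invariant function $Z_j\ge0$, $Z_j\not\equiv0$, on $S$ which is supported on $\partial K_j$ and its images, away from the contact points, and such that $\nn\cdot\ee_1>0$ on $\partial K_j\cap\operatorname{supp}Z_j$.

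\begin{lemma}\label{lma:outer}
The operator
\[\A\colon X\times\R^N\to C_G^\alpha(S),\qquad\A(w,\gamma,c)\coloneqq D\E_0(0)(w,\gamma)-\sum_{j=1}^Nc_jZ_j,\]
is an isomorphism.
\end{lemma}
\begin{proof}
Put $\xi=wV\cdot\nn$. On the rings, $D\E_0(0)$ is the left-hand side of \eqref{eq:linearised}, and on the balls it is $-\Delta_S\xi-2\xi$. Up to compact terms it equals $-\Delta_S\xi$. The number of scalar unknowns $(\gamma,c)$ equals the number of constraints in \eqref{eq:contact}. So $\A$ is Fredholm of index zero.

Let $\A(w,\gamma,c)=0$. If the hub is a ring, then $\xi$ and $\gamma$ vanish there by non-degeneracy. If it is a ball, then $\xi$ is a linear function there, and hence zero by $G_2$-invariance. On $\partial K_j$, $1\le j\le N$, testing with $\nn\cdot\ee_1$ gives $c_j=0$. Then $\xi=b_j\nn\cdot\ee_1$ for some $b_j\in\R$, since $\xi$ is even in $x_2$ and $x_3$. Now \eqref{eq:contact} yields successively $b_1=\dots=b_N=0$ and $\xi(P_{N+1}^+)=0$. The non-degeneracy of the rim completes the proof.
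\end{proof}

\subsection{Opening the necks}
Let $\tau>0$ be small, and put
\[\delta\coloneqq\tau^{1/4},\qquad\beta\coloneqq\tfrac18,\qquad\ell\coloneqq|\log\tau|.\]
For a function $\varphi(t,\theta)$ on $\R\times\T$, we denote by $|\varphi|_{i,t}$ its $C^{i,\alpha}$ norm on $[t-1,t+1]\times\T$. We call $\varphi$ \emph{symmetric} if it is invariant under $\theta\mapsto-\theta$ and $\theta\mapsto\pi-\theta$. Our unknown is a tuple $(w,\gamma,(\varphi_j),(\tau_j))$, $1\le j\le N+1$, in the convex set $\K$ defined by
\[\|(w,\gamma)\|_X\le\delta,\qquad\tfrac12\tau\le\tau_j\le2\tau,\qquad|\varphi_j|_{2,t}\le\tau(\tau\cosh t)^\beta\quad(t\in\R),\]
with symmetric $\varphi_j$.

Near the $j$th contact point of the deformed bodies, we use coordinates $(y,z)$ centred at that point, where now $y=x_2+ix_3$ and $z$ is a translate of $x_1$. The two bodies are $\{z\ge U_+(y)\}$ and $\{z\le U_-(y)\}$. On a fixed disc, the functions $U_\pm$ are uniformly bounded in $C^{2,\alpha}$, and
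\begin{equation}\label{eq:U}
U_\pm(0)=0,\qquad\nabla U_\pm(0)=0,\qquad U_+-U_-\ge C^{-1}|y|^2.
\end{equation}
Fix smooth cut-off functions with values in $[0,1]$: let $\chi=1$ on $(-\infty,\frac12]$ and $\chi=0$ on $[1,\infty)$, and let $\chi_\pm(t)=1$ for $\pm t\ge2$ and $\chi_\pm(t)=0$ for $\pm t\le1$. Put $a\coloneqq\tau_j\cosh t$. The catenoid $(ae^{i\theta},\tau_jt)$ has the unit normal $\nn_c=(e^{i\theta}\sech t,-\tanh t)$. The vector field
\[W\coloneqq(1-\chi_+-\chi_-)\nn_c+(\chi_++\chi_-)(0,-\coth t)\]
satisfies $W\cdot\nn_c=1$. We replace the two discs $z=U_\pm(y)$, $|y|\le2\delta$, by the neck
\begin{equation}\label{eq:neck}
\big(ae^{i\theta},(\chi_+U_++\chi_-U_-)(ae^{i\theta})\big)+\chi(a/\delta)\big((0,\tau_jt)+\varphi_jW\big),\qquad a\le2\delta.
\end{equation}
For $\pm t\ge2$, this is the graph
\begin{equation}\label{eq:graph}
z=U_\pm(y)+\eta_\pm(y),\qquad\eta_\pm=\chi(a/\delta)(\tau_jt-\varphi_j\coth t),\qquad y=ae^{i\theta}.
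\end{equation}
Since $\varphi_j=o(\tau)$ on the neck, we have $\pm\eta_\pm\ge0$. By \eqref{eq:U}, the two graphs are therefore disjoint. After dilation by $1/\tau_j$, the part $|t|\le3$ is $C^{2,\alpha}$-close to a piece of the standard catenoid. So we obtain a connected, embedded, $G$-invariant surface $\Sigma$ of class $C^{2,\alpha}$, which bounds a domain $\Omega$. Moreover, there is a constant $R$ such that, outside the balls of radius $R\tau$ about the contact points, $\Omega$ is contained in the union of the deformed bodies.

The linearised mean curvature of the catenoid in the direction $\varphi W$ is
\[J_j\varphi\coloneqq-a^{-2}\mathcal J\varphi,\qquad\mathcal J\coloneqq\partial_t^2+\partial_\theta^2+2\sech^2t.\]

\begin{lemma}\label{lma:catenoid}
Let $f$ be symmetric with $|f|_{0,t}\le\cosh^\beta t$ for all $t$. There is a unique symmetric solution of $\mathcal J\varphi=f$ which is $O(\cosh^\beta t)$ and for which $\varphi$ and $\partial_t\varphi$ have mean zero on $\{t=0\}$. It satisfies $|\varphi|_{2,t}\le C\cosh^\beta t$.
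\end{lemma}
\begin{proof}
Only the modes $\cos l\theta$ with even $l$ occur. For $l=0$, the homogeneous solutions are $\tanh t$ and $t\tanh t-1$. The solution with zero Cauchy data at $t=0$ is thus given by a kernel bounded by $2+|t-t'|$, and it is $O(\cosh^\beta t)$. For $l\ge2$, the operator $\partial_t^2-l^2+2\sech^2t$ obeys the maximum principle, and
\[(\partial_t^2-l^2+2\sech^2t)\cosh^\beta t\le-(l^2-2-\beta)\cosh^\beta t.\]
So this mode has a solution bounded by $Cl^{-2}\cosh^\beta t$. It is unique, as non-trivial homogeneous solutions grow like $e^{l|t|}$ at one end at least. We sum over $l$ and apply interior Schauder estimates.
\end{proof}
We denote the resulting right inverse of $J_j$ by $J_j^{-1}$.

\subsection{The flow}
Near a contact point $P$, write $\uu_0=\nabla\Phi_0$ in each of the two bodies, with $\Phi_0(P)=0$. Define a curl-free field $\tilde\uu\in C^{1,\alpha}(\overline\Omega)$ by
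\[\tilde\uu\coloneqq\nabla\Big(\Big(1-\chi\Big(\frac{|x-P|}{2R\tau}\Big)\Big)\Phi_0\Big)\]
near the contact points, and by $\tilde\uu\coloneqq\uu_0$ elsewhere. Let $\psi\in C^{2,\alpha}(\overline\Omega)$ be the solution with mean zero of
\begin{equation}\label{eq:psi}
\Delta\psi=-\dv\tilde\uu\quad\text{in }\Omega,\qquad\partial_{\nn}\psi=-\tilde\uu\cdot\nn\quad\text{on }\Sigma.
\end{equation}
Then $\uu\coloneqq\tilde\uu+\nabla\psi$ satisfies \eqref{eq:harmonic} and \eqref{eq:tangent}. The reflection in $x_2=0$ reverses $\tilde\uu$, while the other two generators of $G$ preserve it. By uniqueness, $\psi$ is odd in $x_2$ and invariant under the other two generators. It remains to make the $G$-invariant function
\[\E\coloneqq H+\tfrac12|\uu|^2-2\]
vanish on $\Sigma$.

The circle $t=0$ on the $j$th neck is a curve in the plane $z=0$, and it bounds a disc $B_j\subset\overline\Omega$. Let $\bm\mu$ be the unit conormal along this curve which points towards $t>0$, and let $p=2-\frac12|\uu|^2$. The \emph{force} transmitted by the neck is
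\[F_j\coloneqq\int_{\partial B_j}\bm\mu\cdot\ee_1\,dl-\int_{B_j}\big(p+(\uu\cdot\ee_1)^2\big)\,dS.\]
For $1\le j\le N$, let $\Sigma_j$ be the part of $\Sigma$ between $\partial B_j$ and $\partial B_{j+1}$ which comes from the ball $K_j$. We integrate $\Delta_\Sigma x_1=-H\nn\cdot\ee_1$ over $\Sigma_j$, and $\dv(\uu\otimes\uu+pI)=0$ over the region enclosed by $\Sigma_j$, $B_j$ and $B_{j+1}$. Since $\E=H-p$ and $\uu\cdot\nn=0$ on $\Sigma_j$, this gives
\begin{equation}\label{eq:force}
\int_{\Sigma_j}\E\,\nn\cdot\ee_1\,dS=F_j-F_{j+1}.
\end{equation}

\subsection{Fixed-point formulation}
We identify $\Sigma$, outside the parts $|t|<2$ of the necks, with a subset of $S$, using the coordinate $y$ on the graphs \eqref{eq:graph}. Let $\E_0^\pm(y)$ be the values of $\E_0=\E_0(w,\gamma)$ on the two bodies near a contact point. We define the \emph{defect} $\D$ on $\Sigma$ by
\[\D\coloneqq\E-(\chi_+\E_0^++\chi_-\E_0^-)(ae^{i\theta})\quad\text{on the necks},\qquad\D\coloneqq\E-\E_0\quad\text{elsewhere}.\]
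Let $\D_{\mathrm{out}}$ equal $(1-\chi(4a/\delta))\D$ on the necks and $\D$ elsewhere. It vanishes for $a\le\delta/8$, so extending it by zero we can regard it as an element of $C_G^\alpha(S)$. We now define a map $\M\colon(w,\gamma,(\varphi_j),(\tau_j))\mapsto(w',\gamma',(\varphi_j'),(\tau_j'))$ on $\K$, together with an auxiliary vector $c\in\R^N$, by
\begin{subequations}\label{eq:M}
\begin{align}
(w',\gamma',c)&\coloneqq\A^{-1}\big(D\E_0(0)(w,\gamma)-\E_0(w,\gamma)-\D_{\mathrm{out}}\big),\label{eq:M1}\\
\varphi_j'&\coloneqq J_j^{-1}\big(\chi(2a/\delta)(J_j\varphi_j-\D)\big),\label{eq:M2}\\
\tau_j'&\coloneqq\tau_j+\tau-F_j/(2\pi).\label{eq:M3}
\end{align}
\end{subequations}

\begin{lemma}\label{lma:fixed}
At a fixed point of $\M$, the pair $(\Omega,\uu)$ is a smooth solution of \eqref{eq:problem} with $Q=2$.
\end{lemma}
\begin{proof}
By \eqref{eq:M2}, $\D=0$ for $a\le\delta/4$, and so $\D_{\mathrm{out}}=\D$ on $\Sigma$. By \eqref{eq:M1}, $\E_0+\D_{\mathrm{out}}=\sum c_jZ_j$ on $S$. In particular, $\E_0^\pm=0$ for $|y|\le\delta/8$. Altogether, $\E=\sum c_jZ_j$ on $\Sigma$. By \eqref{eq:M3}, all forces $F_j$ equal $2\pi\tau$. So \eqref{eq:force} gives $c_j\int_{\Sigma_j}Z_j\,\nn\cdot\ee_1\,dS=0$. The integral is positive, whence $c=0$ and $\E=0$.

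If $\Sigma$ is of class $C^{i,\alpha}$, $i\ge2$, then $\uu\in C^{i-1,\alpha}(\overline\Omega)$, because locally $\uu$ is the gradient of a harmonic function with zero Neumann data. Then $H\in C^{i-1,\alpha}$ by \eqref{eq:Bernoulli}, and $\Sigma$ is of class $C^{i+1,\alpha}$. Smoothness follows by induction.
\end{proof}

\section{Drops of arbitrary genus}\label{sec:Main}
We can now state our main result, which consists of a classification and a gluing statement.

\begin{theorem}\label{thm:Main}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item For every $g\ge1$, problem \eqref{eq:problem} has infinitely many solutions, no two of them with similar domains, for which $\Sigma$ is a smooth, closed, connected, embedded surface of genus $g$ and $\uu\in C^\infty(\overline\Omega)$. The only smooth solutions of genus zero are balls at rest.
\item For every wheel and all sufficiently small $\tau>0$, there is a smooth solution $(\Omega_\tau,\uu_\tau)$ with $Q=2$, whose $G_m$-invariant embedded surface arises from the wheel by opening a neck at each contact point. As $\tau\to0$,
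\begin{enumerate}[label=(\roman*)]
\item away from the contact points, $\partial\Omega_\tau$ converges in $C^2$ to the surface of the wheel;
\item $\uu_\tau$ converges, locally uniformly inside the bodies, to the flow of the rings and to zero in the balls;
\item each neck, recentred and dilated by $1/\tau$, converges locally in $C^2$ to a catenoid with waist radius one.
\end{enumerate}
\end{enumerate}
\end{theorem}

Let us first explain how (a) follows from (b). If $\Sigma$ has genus zero, then $\Omega$ has first Betti number zero. So $\uu$ is the gradient of a harmonic function with zero Neumann data, $\uu=0$, and Alexandrov's theorem applies. Genus one is covered by the rings $R_\kappa$. For a wheel, the genus of $\partial\Omega_\tau$ is
\[\#\{\text{rings}\}+\#\{\text{necks}\}-\#\{\text{bodies}\}+1.\]
This is $1+(2N+2)-(2N+2)+1=2$ in case (a) of Proposition \ref{prop:wheels}, and $2+2m-(m+2)+1=m+1$ in case (b). So every $g\ge2$ occurs. The product of the diameter and the largest principal curvature tends to infinity as $\tau\to0$, so infinitely many of these domains are pairwise not similar.

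For (b), we have to find a fixed point of $\M$. All estimates below are uniform on $\K$. For $x\in\overline\Omega$, let $d=d(x)$ be the maximum of $\tau$ and the distance from $x$ to the contact points of the deformed bodies. On the necks, $d$ is comparable to $a$. For functions on $\overline\Omega$ or $\Sigma$, we understand $f=O(b(d))$ in the scaled Hölder sense, that is,
\[|f|+d^\alpha[f]_\alpha\le Cb(d)\]
on a neighbourhood of each point whose size is a small fixed multiple of $d$. Distances are intrinsic, so the two sides of a gap are treated separately. On the necks, such a bound is equivalent to a bound for $|f|_{0,t}$. From \eqref{eq:U} and \eqref{eq:graph} we read off that
\begin{equation}\label{eq:sizes}
\begin{gathered}
\nabla^iU_\pm=O(d^{2-i}),\qquad\nabla^i\eta_\pm=O(\tau\ell d^{-i})\qquad(i=0,1,2),\\
\nabla^i\eta_\pm=O(\tau d^{-i})\quad\text{for }a\le\delta/2\qquad(i=1,2).
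\end{gathered}
\end{equation}
The segment from $(y,U_\pm)$ to $(y,U_\pm+\eta_\pm)$ lies in the corresponding body, where $\uu_0$ is bounded in $C^{1,\alpha}$. Integrating $\partial_z\uu_0$ along it, we obtain
\begin{equation}\label{eq:shift}
\uu_0(y,U_\pm+\eta_\pm)-\uu_0(y,U_\pm)=O(\tau\ell).
\end{equation}

\begin{lemma}\label{lma:flow}
We have $\nabla\psi=O(\varepsilon d^{-3/2})$ on $\overline\Omega$, where $\varepsilon\coloneqq\tau\ell\delta^{1/2}$.
\end{lemma}
\begin{proof}
The data in \eqref{eq:psi} vanish for $d\ge4\delta$. We claim that, for $d\le4\delta$,
\begin{equation}\label{eq:data}
d\,\dv\tilde\uu=O(\tau\ell/d),\qquad\tilde\uu\cdot\nn=O(\tau\ell/d).
\end{equation}
Where $d\le4R\tau$, we have $\Phi_0=O(\tau)$, and hence $\tilde\uu=O(1)$ and $\dv\tilde\uu=O(1/\tau)$. Elsewhere, $\tilde\uu=\uu_0$ is divergence-free, and $\Sigma$ consists of the graphs \eqref{eq:graph}. Since $\uu_0(y,U_\pm)\cdot(\nabla U_\pm,-1)=0$, the estimates \eqref{eq:sizes} and \eqref{eq:shift} give
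\[\uu_0(y,U_\pm+\eta_\pm)\cdot(\nabla U_\pm+\nabla\eta_\pm,-1)=O(\tau\ell/d).\]
This proves \eqref{eq:data}.

Fix a large constant $R'$. Around a contact point $P$ on the $x_1$-axis, we cover $\Omega\cap\{d\le4\delta\}$ by the piece $\Omega\cap\{|x-P|<R'\tau\}$ and by the two components of $\Omega$ in each of the following dyadic shells. After dilation to unit size, the first piece is a small perturbation of a piece of a solid catenoid, and the others are small perturbations of half a spherical shell. Indeed, the heights of the graphs, divided by $d$, are $O(d+(\tau/d)\log(2d/\tau))$, and their slopes are small as well. So the Poincaré and trace inequalities hold with uniform constants.

Each piece $\Omega'$ is connected and symmetric under $x_2\mapsto-x_2$. As $\psi$ is odd, it has mean zero on $\Omega'$. If $\Omega'$ has size $d$, we conclude that
\[d^{-1}\|\psi\|_{L^1(\Omega')}+\|\psi\|_{L^1(\Sigma\cap\partial\Omega')}\le Cd^{3/2}\|\nabla\psi\|_{L^2(\Omega')}.\]
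The same holds on the other spokes by symmetry. Testing \eqref{eq:psi} with $\psi$ and using \eqref{eq:data}, we get
\[\|\nabla\psi\|_{L^2(\Omega)}^2=\int_\Omega\psi\dv\tilde\uu-\int_\Sigma\psi\,\tilde\uu\cdot\nn\le C\sum_{d\text{ dyadic},\ d\le C\delta}\tau\ell d^{1/2}\|\nabla\psi\|_{L^2(\Omega)}.\]
Thus $\|\nabla\psi\|_{L^2(\Omega)}\le C\varepsilon$.

At scale $d$, the boundary of $\Omega$ is uniformly of class $C^{2,\alpha}$. The local $C^{1,\alpha}$ estimate for the Neumann problem therefore bounds $\nabla\psi$, in the scaled Hölder norm, by a multiple of $d^{-3/2}\|\nabla\psi\|_{L^2(\Omega)}$ plus the local size of the quantities in \eqref{eq:data}. Since $\tau\ell/d\le C\varepsilon d^{-3/2}$ for $d\le C\delta$, the lemma follows.
\end{proof}

\begin{lemma}\label{lma:defect}
For small $\tau$, we have
\begin{enumerate}[label=(\alph*)]
\item $\D-J_j\varphi_j=O(\ell^2\tau^{1/8}\cdot\tau d^{\beta-2})$ on the part $a\le\delta/2$ of the $j$th neck;
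\item $\|\D_{\mathrm{out}}\|_{C^\alpha(S)}\le C\ell\tau^{3/8}$;
\item $|F_j-2\pi\tau_j|\le C\tau^{9/8}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Here $\chi(a/\delta)=1$. Let $H_c$ be the mean curvature of the surface $(ae^{i\theta},\tau_jt)+\varphi_jW$. At scale $d$, the catenoid has uniformly bounded geometry, and $\varphi_j/d=O(\tau d^{\beta-1})$ is small. By Taylor's formula,
\[H_c=J_j\varphi_j+O(\tau^2d^{2\beta-3}).\]
Let $H_\pm$ be the mean curvatures of the two bodies. We claim that
\begin{equation}\label{eq:H}
H=H_c+\chi_+H_++\chi_-H_-+O(\tau/d).
\end{equation}
For $|t|\le3$, the terms with $U_\pm$ in \eqref{eq:neck} are of size $\tau^2$ at scale $\tau$. They change the mean curvature by $O(1)=O(\tau/d)$, and also $H_\pm=O(1)$. For $\pm t\ge2$, the mean curvature of a graph $z=f(y)$ has the form $\pm M(\nabla f):\nabla^2f$ with a smooth matrix $M$. Dropping the index $\pm$ on $U$ and $\eta$, we see that $\pm(H-H_c-H_\pm)$ equals
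\[\big(M(\nabla U+\nabla\eta)-M(\nabla U)\big):\nabla^2U+\big(M(\nabla U+\nabla\eta)-M(\nabla\eta)\big):\nabla^2\eta.\]
By \eqref{eq:sizes}, this is $O(\tau/d)$, and \eqref{eq:H} is proved.

The rest of $\D$ is the difference between $\frac12|\uu|^2-2$ and $\sum_\pm\chi_\pm(\frac12|\uu_0(y,U_\pm)|^2-2)$. With $\tilde\uu$ in place of $\uu$, this difference is $O(1)$ for $d\le4R\tau$, and it is $O(\tau\ell)$ elsewhere by \eqref{eq:shift}. Together with Lemma \ref{lma:flow}, we obtain
\[\D-J_j\varphi_j=O\big(\tau^2d^{2\beta-3}+\tau d^{-1}+\tau\ell+\varepsilon d^{-3/2}+\varepsilon^2d^{-3}\big).\]
We divide by $\tau d^{\beta-2}$ and use $\tau\le d\le C\delta$. The five terms are then bounded by multiples of
\[\tau^\beta,\qquad\delta^{1-\beta},\qquad\ell\delta^{2-\beta},\qquad\ell\delta^{1-\beta},\qquad\ell^2\delta\tau^{-\beta},\]
respectively. Each of them is at most $\ell^2\tau^{1/8}$.

(b) On the support of $\D_{\mathrm{out}}$, we have $d\ge\delta/C$. There, \eqref{eq:sizes} shows that the mean curvatures of $\Sigma$ and of the deformed bodies differ by $O(\tau\ell\delta^{-2})$. By \eqref{eq:shift} and Lemma \ref{lma:flow}, the velocities differ by $O(\tau\ell\delta^{-1})$. Passing to the unscaled Hölder norm costs a factor $\delta^{-\alpha}$, and $\tau\ell\delta^{-5/2}=\ell\tau^{3/8}$.

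(c) Near $t=0$ the neck is a perturbation of the catenoid of relative size $\tau^\beta$. So the first integral in $F_j$ is $2\pi\tau_j+O(\tau^{1+\beta})$. By Lemma \ref{lma:flow}, the second is bounded by $C\tau^2(1+\varepsilon^2\tau^{-3})=C(\tau^2+\ell^2\tau^{5/4})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Main}(b)]
By Lemmas \ref{lma:outer}, \ref{lma:catenoid} and \ref{lma:defect}, the map \eqref{eq:M} satisfies
\begin{gather*}
\|(w',\gamma')\|_X+|c|\le C(\delta^2+\ell\tau^{3/8}),\qquad|\tau_j'-\tau|\le C\tau^{9/8},\\
|\varphi_j'|_{2,t}\le C\ell^2\tau^{1/8}\cdot\tau(\tau\cosh t)^\beta.
\end{gather*}
It preserves the symmetries, and $\delta=\tau^{1/4}$. Hence $\M(\K)\subset\K$ for small $\tau$.

Fix such a $\tau$. We equip $\K$ with the topology of $C^2(S)$ for $w$, of $C^2_{\mathrm{loc}}(\R\times\T)$ for the $\varphi_j$, and with the usual topology for $\gamma$ and the $\tau_j$. By the Arzelà--Ascoli theorem, $\K$ is a compact convex subset of a Fréchet space.

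To see that $\M$ is continuous, take a convergent sequence in $\K$. The corresponding surfaces converge in $C^2$ and are bounded in $C^{2,\alpha}$. The solutions of the Neumann problems defining $\uu_0$ and $\psi$, pulled back to fixed domains, are then bounded in $C^{2,\alpha}$. By compactness and uniqueness, they converge in $C^2$ to the solutions for the limit. So the forces $F_j$ converge, and the functions to which $\A^{-1}$ and $J_j^{-1}$ are applied in \eqref{eq:M} converge uniformly. The images under $\M$ stay in the compact set $\K$, and the vectors $c$ are bounded. Every limit point solves the linear equations \eqref{eq:M} for the limit. By the uniqueness in Lemmas \ref{lma:outer} and \ref{lma:catenoid}, it is the image of the limit.

The Schauder--Tychonoff theorem states that a continuous self-map of a non-empty compact convex subset of a locally convex space has a fixed point. So $\M$ has a fixed point, and Lemma \ref{lma:fixed} gives the solution $(\Omega_\tau,\uu_\tau)$. Statements (i) and (ii) follow from $\|(w,\gamma)\|_X\le\delta$ and Lemma \ref{lma:flow}. Statement (iii) follows from \eqref{eq:neck}, since $\tau_j=\tau+O(\tau^{9/8})$ and $\varphi_j/\tau\to0$ locally in $C^2$.
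\end{proof}

\begin{remark}
It is instructive to see where the construction would fail without motion. Identity \eqref{eq:force} passes the tension $2\pi\tau$ from ball to ball, and a string of balls cannot end freely. The rim absorbs this tension because of Lemma \ref{lma:key}, and the leading term $\frac14(k^2-\kappa^2)^2$ in \eqref{eq:hoop} has the same form as the bending stiffness of an elastic hoop. Its zero at $k=\kappa$ corresponds to translations, which is why at least two spokes are needed. Our proof uses the two mirror planes through each neck, and it says nothing about the dynamical stability of the drops.
\end{remark}

\end{document}
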